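# Local groupoids, periods, and non-sofic Lie groups

Claude

*Autonomous unpublished manuscript*

## Abstract

Bowen and Burton extended soficity to locally compact groups and asked whether every unimodular group is sofic. We show that this fails for connected Lie groups, and also for closed subgroups of $\mathrm{SL}_8(\mathbb R)$. We treat a sofic approximation as a local groupoid. The obstruction is of the kind that prevents a local Lie groupoid from being globalized: a group of periods that is not discrete.

Three results are obtained. The first says that if a central extension of a sofic Kazhdan group by $\mathbb R$ splits abstractly, then it splits continuously. The second says that a connected sofic Kazhdan Lie group has a discrete period group. The third exhibits two explicit families of groups, one connected and one linear, which are sofic exactly when a real parameter is rational.

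## Introduction

We first describe the problem, then the obstruction and the results that follow from it. An outline closes the introduction. Topological groups are always locally compact, Hausdorff and second countable, and $\mathbb T=\mathbb R/\mathbb Z$.

### Soficity of Lie groups

A countable group is sofic if it can be imitated by approximate actions on finite sets. For a locally compact group $G$, Bowen and Burton [BB] replace finite sets by spaces of finite volume that are locally modeled on $G$. Most points of such a space must lie at the center of a large embedded piece of $G$.

They show that sofic groups are unimodular, that unimodular amenable groups are sofic, and that groups with a sofic lattice are sofic. Among their open problems is whether every unimodular group is sofic. We address the two most classical cases:

> *Is every connected unimodular Lie group sofic? Is every unimodular linear group sofic?*

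There were reasons to expect positive answers. Solvable groups are amenable, and linear semisimple groups have residually finite lattices. Discrete linear groups are sofic by a theorem of Mal'cev.

Negative results on soficity are recent. The Aldous–Lyons conjecture was disproved in [BCLV, BCV], and a non-sofic discrete group was announced by OpenAI in 2026. Neither result supplies a connected or a linear group, and we use neither. To our knowledge, no example in these two classes was known.

### Periods as an obstruction

Michiels [M] (see also [FM]) shows that the associative completion of a suitable local Lie groupoid is smooth exactly when its associators are uniformly discrete. He identifies the associators with the monodromy of Crainic and Fernandes [CF] by cutting a sphere into small triangles and adding up their contributions. His model example lives over $\mathbb S^2\times\mathbb S^2$, with a product twisted by the two areas, weighted by $1$ and $\lambda$. It can be globalized near the units only when $\lambda$ is rational. This phenomenon goes back to Almeida and Molino [AM].

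We apply the same idea to the local groupoid of a sofic approximation. A central extension of $G$ attaches a real number to each triangle of this groupoid. As in [M], these numbers are governed by countably many combinatorial data, so only the additive relations among them matter. Incommensurable periods make it possible to remove them altogether. Property (T) forbids this.

**Theorem 1.** *Let $G$ be a sofic group with property (T). If a central extension of $G$ by $\mathbb R$ splits as an extension of abstract groups, then it splits continuously.*

Let $G$ be a connected Lie group with Lie algebra $\mathfrak g$. Its *period group* is the image of the natural map $\pi_1(G)\to\mathfrak g/[\mathfrak g,\mathfrak g]$.

**Theorem 2.** *If a connected Lie group with property (T) is sofic, then its period group is discrete. Equivalently, its commutator subgroup is closed.*

For example, let $\zeta$ be a central element of infinite order in the universal cover of $\mathrm{Sp}_4(\mathbb R)$. For irrational $\theta$, the connected, unimodular, 11-dimensional Lie group
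$$\big(\widetilde{\mathrm{Sp}}_4(\mathbb R)\times\mathbb T\big)\big/\langle(\zeta,\theta)\rangle$$
is not sofic. In the next result the obstruction is the only one.

**Theorem 3.** *There are explicit families of unimodular groups $G_\theta$ and $H_\theta$, for $\theta\in\mathbb R\setminus\{0\}$, such that*

1. *the $G_\theta$ are connected 16-dimensional Lie groups, all locally isomorphic;*
2. *the $H_\theta$ are closed subgroups of $\mathrm{SL}_8(\mathbb R)$;*
3. *each of $G_\theta$ and $H_\theta$ is sofic if and only if $\theta$ is rational.*

These families also show that soficity is not preserved by passing to a closed unimodular subgroup, to a quotient by a discrete central subgroup, or to a central extension by a circle.

### Outline

Section 1 collects the definitions and the standard facts we need. Nothing in it is new.

In Section 2, we attach a local groupoid to a sofic approximation and lift it to an abstractly split extension. The viewpoint comes from [M], although no theorem of [M] is invoked.

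In Section 3, we show that property (T) rules out such a lift. The rounding of sets and the greedy partition used there are adapted from Kun's expander decomposition theorem [K]. That expansion restricts the symmetries of an approximation is an idea of Kun and Thom [KT]. What we add is a one-parameter group of exact symmetries, which cuts any piece of the partition in half. Central extensions of Kazhdan groups were used earlier as obstructions to lifting and stability in [ISW], and to soficity, conditionally, in [GT].

In Section 4, we prove the three theorems.

## 1. Preliminaries

In this section, we recall sofic approximations and property (T). We write $|A|$ for the measure of a set $A$.

### Local $G$-spaces

The following definitions are those of [BB].

**Definition 1.1.** A *local $G$-space* is a non-empty, locally compact, second countable Hausdorff space $M$ with a continuous map $(p,g)\mapsto p.g$, defined on an open subset of $M\times G$, such that

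- $p.1=p$ for all $p$;
- if $p.g$ is defined, then $(p.g).g^{-1}$ is defined and equals $p$;
- $(p.g).h=p.gh$ whenever both sides are defined;
- for each $p$, the map $g\mapsto p.g$ takes some open neighborhood of $1$ homeomorphically onto an open neighborhood of $p$.

The charts in the last condition differ locally by left translations. A left Haar measure on $G$ therefore induces a measure on $M$.

Let $U$ be a precompact open neighborhood of $1$. Write $M[U]$ for the set of $p\in M$ with the following two properties:

- $g\mapsto p.g$ is a homeomorphism from $U$ onto an open set;
- $(p.g).h$ is defined and equals $p.gh$ whenever $g,h,gh\in U$.

For such $p$, the map $g\mapsto p.g$ preserves measure on $U$, since it is injective and is locally a chart composed with a left translation.

**Definition 1.2.** A local $G$-space $M$ is a *$(U,\varepsilon)$-approximation* if $|M|<\infty$ and there is a Borel set $M_0\subset M[U]$ with $|M\setminus M_0|\le\varepsilon|M|$. The group $G$ is *sofic* if it has $(U_n,\varepsilon_n)$-approximations with $U_n$ increasing to $G$ and $\varepsilon_n\to0$.

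**Example 1.3 (Lattices).** A group with a residually finite lattice $\Gamma$ is sofic. Take normal subgroups $\Gamma_n$ of finite index that decrease to $\{1\}$, and let $M=\Gamma_n\backslash G$. The point $\Gamma_ng$ lies in $M[U]$ exactly when $g^{-1}\Gamma_ng\cap UU^{-1}=\{1\}$. This condition depends only on $\Gamma g$, and for each $g$ it holds for all large $n$. So $|M[U]|/|M|\to1$. ◀

### Property (T)

We use the following facts from [BHV].

**(T1)** A group with property (T) is compactly generated and unimodular, and has no non-zero continuous homomorphism to $\mathbb R$. The property passes to quotients and to finite products. A group with a lattice has (T) if and only if the lattice does. The groups $\mathrm{SL}_3(\mathbb R)$ and $\widetilde{\mathrm{Sp}}_4(\mathbb R)$ have (T).

**(T2)** (Serre; [BHV, Theorem 1.7.11].) Let $Z$ be a closed central subgroup of $H$. If $H/Z$ has (T) and $H/\overline{[H,H]}$ is compact, then $H$ has (T).

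**(T3)** ([BHV, §6.2].) Let $H$ have (T). Let $\nu$ be a symmetric probability measure on $H$ whose density is continuous, compactly supported, and positive on a compact generating neighborhood of $1$. Then there is $\kappa\in(0,1)$ such that, in every unitary representation $\rho$, the operator $\rho(\nu*\nu)$ has norm at most $1-\kappa$ on the orthogonal complement of the invariant vectors.

We also use a standard fact about functions of positive type [F, §3.3]. Such a function $\psi\in L^\infty(H)$ agrees almost everywhere with $\langle\rho(\cdot)\xi,\xi\rangle$, for a unitary representation $\rho$ and a vector $\xi$ with $\|\xi\|^2=\|\psi\|_\infty$.

## 2. Lifts of local groupoids

In this section, we lift an approximation of $G$ to a central extension. Throughout, $G$ is unimodular and
$$0\to\mathbb R\xrightarrow{\ \iota\ }\hat G\xrightarrow{\ \pi\ }G\to1$$
is a central extension of topological groups.

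We fix a Borel section $s$ of $\pi$. We normalize the Haar measure of $\hat G$ to be the product measure in the coordinates $(g,t)\mapsto s(g)\iota(t)$. It is then the product measure in the coordinates given by any other Borel section as well.

### 2.1 Definitions

Let $V$ be a symmetric, precompact, open neighborhood of $1$ in $G$, and put $\hat V=\pi^{-1}(V)$. Let $M$ be a $(U,\varepsilon)$-approximation with $V^3\subset U$, and let $M_0$ be as in Definition 1.2. Consider the open set
$$M_1=\{p_0.v : p_0\in M_0,\ v\in V\}\supset M_0 .$$

If $p=p_0.v$ and $g,h\in V$, then
$$p.g=p_0.vg,\qquad (p.g).h=p_0.vgh=p.gh. \tag{2.1}$$
So for fixed $g\in V$, the map $p\mapsto p.g$ is defined on all of $M_1$. It is injective, and in the chart at $p_0$ it is a right translation. Since $G$ is unimodular, it preserves measure.

**Definition 2.1.** The *local groupoid* of the approximation is
$$\mathcal G=\{(p,g)\in M_1\times V: p.g\in M_1\}.$$
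The product of two arrows $(p,g)$ and $(p.g,h)$ is defined when $gh\in V$, and equals $(p,gh)$. We call such a pair of arrows a *triangle*.

**Definition 2.2.** A *lift* of $\mathcal G$ is a Borel map $\ell:\mathcal G\to\hat G$ with $\pi(\ell(p,g))=g$. The *defect* of a triangle is the real number $a$ such that
$$\ell(p,g)\,\ell(p.g,h)=\iota(a)\,\ell(p,gh).$$
A lift is *flat* if all defects vanish.

**Remark.** The defect plays the role of the area of a triangle in the examples of [M]. Its sums over closed oriented triangulated surfaces do not depend on the lift. These sums are the periods that obstruct flatness.

### 2.2 Existence of flat lifts

An abstract splitting gives a multiplicative map $\mathcal G\to\hat G$ at once, but this map need not be measurable. The point of the next proof is that the splitting only has to be evaluated on countably many elements.

**Proposition 2.3.** *If $\pi$ has a section $\sigma:G\to\hat G$ that is a homomorphism of abstract groups, then $\mathcal G$ has a flat lift.*

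*Proof.* Choose countably many points $p_i\in M_0$ such that the open sets $p_i.V$ cover $M_1$. Choose a Borel partition $M_1=\bigsqcup_i D_i$ with $D_i\subset p_i.V$. For $p\in D_i$, let $u(p)$ be the unique element of $V$ with $p=p_i.u(p)$. The map $u$ is Borel. For $(p,g)\in\mathcal G$, put
$$e(p,g)=u(p)\,g\,u(p.g)^{-1}\in V^3 .$$

If $p\in D_i$ and $p.g\in D_j$, then (2.1) gives
$$p_i.e(p,g)=(p.g).u(p.g)^{-1}=p_j .$$
At most one element of $U$ carries $p_i$ to $p_j$. Hence the Borel map $e$ takes only countably many values, and $\sigma\circ e$ is Borel. Define
$$\ell(p,g)=s(u(p))^{-1}\,\sigma(e(p,g))\,s(u(p.g)).$$
This is a lift. On a triangle we have $e(p,g)\,e(p.g,h)=e(p,gh)$. Since $\sigma$ is a homomorphism, $\ell$ is flat. ∎

### 2.3 The space defined by a flat lift

Suppose that $\ell$ is a flat lift. Put
$$Y=M_1\times\mathbb R,\qquad Y_0=M_0\times\mathbb R,\qquad \tau_r(p,t)=(p,t+r).$$
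Let $\gamma\in\hat V$ and $g=\pi(\gamma)$. If $(p,g)\in\mathcal G$, define a real number $\beta(p,\gamma)$ and a point $(p,t).\gamma\in Y$ by
$$\gamma=\ell(p,g)\,\iota(\beta(p,\gamma)),\qquad (p,t).\gamma=(p.g,\ t+\beta(p,\gamma)).$$
This partial action has three properties.

**(Y1)** We have $y.1=y$. If $y.\gamma$ is defined and $\gamma',\gamma\gamma'\in\hat V$, then $(y.\gamma).\gamma'=y.\gamma\gamma'$, one side being defined exactly when the other is.

This follows from (2.1), from flatness, and from the centrality of $\iota(\mathbb R)$.

**(Y2)** For each $\gamma\in\hat V$, the map $y\mapsto y.\gamma$ is a measure-preserving bijection between Borel subsets of $Y$. It commutes with every $\tau_r$.

Indeed, it covers $p\mapsto p.g$ and is a translation on each fiber.

**(Y3)** For $y\in Y_0$, the map $\gamma\mapsto y.\gamma$ is defined on all of $\hat V$. It is injective and preserves measure.

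Indeed, for $y=(p,t)$ it sends $\ell(p,g)\iota(r)$ to $(p.g,t+r)$.

## 3. Flat lifts and property (T)

We keep the notation of Section 2. The goal of this section is the following result.

**Proposition 3.1.** *Suppose that $\hat G$ has property (T). Then there are $V$ and $\varepsilon>0$ such that no $(U,\varepsilon)$-approximation with $V^3\subset U$ has a local groupoid with a flat lift.*

The plan is to cut a large part of $Y$ into pieces with small boundary, none of which can be cut much further. Intersecting a piece with one of its translates will then cut it in half.

### 3.1 Choice of constants

Apply (T3) to $\hat G$, obtaining $\nu$ and $\kappa$. Let $\mu=\nu*\nu$, and let $m$ be an upper bound for the density of $\mu$. Put
$$\delta=\kappa/120,\qquad \varepsilon=\delta/20,$$
and fix an integer $k$ with $4/\sqrt k\le\delta/20$.

Call a bounded Borel function $\psi$ on $\hat G$ *positive definite on* a compact set $C$ if
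$$\iint\psi(\gamma\gamma'^{-1})\,a(\gamma)\,\overline{a(\gamma')}\,d\gamma\,d\gamma'\ge0$$
for every continuous function $a$ supported in $C$.

**Lemma 3.2.** *There is a compact symmetric set $C\ni1$ such that every Borel function $\psi:\hat G\to[0,1]$ that is positive definite on $C$ satisfies*
$$1-\int\psi\,d\mu^{*k}\ \le\ \frac1\kappa\Big(1-\int\psi\,d\mu\Big)+\frac1{120}.$$

This lemma and the next one are proved at the end of the section. We choose $V$ so large that $\hat V$ contains $C^2$ and $(\operatorname{supp}\nu)^{2k}$. All these choices depend only on the extension.

### 3.2 Boundaries

Assume from now on that a $(U,\varepsilon)$-approximation with $V^3\subset U$ has a flat lift, and form $Y$. For a function $f$ on $Y$, set
$$Rf(y)=\int f(y.\gamma)\,d\nu(\gamma),$$
where the integrand is $0$ if $y.\gamma$ is undefined.

By (Y1), (Y2) and the symmetry of $\nu$, the operator $R$ is a self-adjoint contraction of $L^2(Y)$. It preserves non-negative functions, satisfies $R1\le1$, and commutes with the $\tau_r$. Put $P=R^2$, so that the spectrum of $P$ lies in $[0,1]$. By (Y1) and (Y3),
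$$P^jf(y)=\int f(y.\gamma)\,d\mu^{*j}(\gamma)\qquad(y\in Y_0,\ 1\le j\le k). \tag{3.1}$$

The *boundary* of a Borel set $A\subset Y$ of finite measure is the number
$$b(A)=|A|-\langle P1_A,1_A\rangle .$$

It is useful to view this number as the size of a cut. Add a point $\infty$ to $Y$, at which all functions vanish. Define a symmetric measure $\omega$ on $(Y\cup\{\infty\})^2$, with no mass at $(\infty,\infty)$, by
$$\omega(A\times B)=\langle P1_A,1_B\rangle,\qquad \omega(A\times\{\infty\})=\int_A(1-P1)\qquad(A,B\subset Y).$$
Then $\omega(A\times(Y\cup\{\infty\}))=|A|$. Taking complements in $Y\cup\{\infty\}$, we have, for real $f\in L^2(Y)$,
$$b(A)=\omega(A\times A^c),\qquad \langle(1-P)f,f\rangle=\tfrac12\iint(f(x)-f(y))^2\,d\omega(x,y). \tag{3.2}$$
In particular,
$$b(A\cap B)\le b(A)+b(B),\qquad b(\tau_rA)=b(A). \tag{3.3}$$

Call a Borel set $F\subset Y_0$ *loose* if $0<|F|<\infty$ and $b(F)\le\delta|F|$.

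**Lemma 3.3.**

(a) *Every loose set has measure at least $1/(2m)$.*

(b) *For every loose set $F$ there is a Borel set $S\subset Y$ with*
$$|S\,\triangle\,F|\le\tfrac1{10}|F|,\qquad b(S)\le\tfrac{\delta}{20}|F| .$$

(c) *For large $N$, the set $X=M_0\times[0,N]$ satisfies $b(X)\le\frac{\delta}{10}|X|$.*

### 3.3 Proof of Proposition 3.1

Take $X$ as in Lemma 3.3(c), and put $X_0=X$. Suppose that $X_{j-1}$ has been defined and contains a loose set. Let $v_j$ be the infimum of the measures of its loose subsets. This number is positive by Lemma 3.3(a).

Choose a loose set $F_j\subset X_{j-1}$ with $|F_j|\le\frac{11}{10}v_j$. Let $S_j$ be the set that Lemma 3.3(b) provides for $F_j$, and put
$$A_j=X_{j-1}\cap S_j,\qquad X_j=X_{j-1}\setminus S_j .$$
Since $F_j\subset X_{j-1}$, we have
$$\tfrac9{10}|F_j|\ \le\ |A_j|\ \le\ \tfrac{11}{10}|F_j|\ <\ 2v_j . \tag{3.4}$$

The sets $A_j$ are disjoint subsets of $X$, and their measures are bounded below. So the process stops after finitely many steps, say $J$. The last set $X_J$ contains no loose set, and we write $A_{J+1}=X_J$. The *pieces* $A_1,\dots,A_{J+1}$ partition $X$.

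We now bound the total boundary of the pieces. Suppose that $x\in A_i$ and $y\notin A_i$. Then either $y\notin X$, or $y$ lies in another piece $A_{i'}$. In the second case, exactly one of $x,y$ lies in $S_j$ for $j=\min(i,i')$. By (3.2) and (3.4),
$$\sum_{i=1}^{J+1}b(A_i)\ \le\ b(X)+2\sum_{j=1}^Jb(S_j)\ \le\ \frac\delta{10}|X|+\frac{\delta}{10}\cdot\frac{10}{9}|X|\ <\ \frac\delta4|X| .$$
Hence some piece $A$ has $|A|>0$ and $b(A)\le\frac\delta4|A|$. This piece is loose, so it is not $X_J$. Thus $A=A_j$ for some $j\le J$.

The function $r\mapsto|A\cap\tau_rA|$ is continuous, because translation is continuous in $L^1(Y)$. It equals $|A|$ at $r=0$ and vanishes for $r>N$. Choose $r$ such that $A'=A\cap\tau_rA$ has measure $|A|/2$. By (3.3),
$$b(A')\le2\,b(A)\le\tfrac\delta2|A|=\delta|A'| .$$
So $A'$ is a loose subset of $X_{j-1}$. But $|A'|<v_j$ by (3.4), which contradicts the definition of $v_j$. ∎

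### Proofs of the lemmas

*Proof of Lemma 3.2.* Suppose that no such set exists. Take increasing compact symmetric sets $C_n\ni1$ whose interiors cover $\hat G$. For each $n$, take a function $\psi_n$ that is positive definite on $C_n$ and violates the inequality.

A subsequence converges weak-$*$ in $L^\infty(\hat G)$ to a function $\psi$ with $0\le\psi\le1$. The double integral in the definition of positive definiteness pairs $\psi_n$ with a fixed function in $L^1(\hat G)$. So $\psi$ is of positive type. Since $\mu$ and $\mu^{*k}$ have densities,
$$1-\int\psi\,d\mu^{*k}\ \ge\ \frac1\kappa\Big(1-\int\psi\,d\mu\Big)+\frac1{120}. \tag{3.5}$$

Write $\psi=\langle\rho(\cdot)\xi,\xi\rangle$ almost everywhere, with $\|\xi\|\le1$. Split $\xi=\xi_0+\xi_1$, where $\xi_0$ is invariant and $\xi_1$ is orthogonal to the invariant vectors. The operator $\rho(\mu)=\rho(\nu)^2$ is positive, so
$$1-\int\psi\,d\mu^{*k}\le1-\|\xi_0\|^2 .$$
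By (T3) and the inequality $\|\xi_1\|^2\le1-\|\xi_0\|^2$,
$$1-\int\psi\,d\mu\ \ge\ 1-\|\xi_0\|^2-(1-\kappa)\|\xi_1\|^2\ \ge\ \kappa\,(1-\|\xi_0\|^2).$$
These two estimates contradict (3.5). ∎

*Proof of Lemma 3.3.* (a) By (3.1) and (Y3), we have $P1_F\le m|F|$ on $Y_0$. Hence $b(F)\ge|F|(1-m|F|)$. Since $\delta\le\frac12$, the claim follows.

(b) For $\gamma\in\hat V$, put
$$\psi(\gamma)=\frac{|\{y\in F: y.\gamma\in F\}|}{|F|},$$
and put $\psi=0$ outside $\hat V$. For $\gamma,\gamma'\in C$, properties (Y1)–(Y3) give
$$|F.\gamma\cap F.\gamma'|=|F|\,\psi(\gamma\gamma'^{-1}).$$
Therefore
$$\iint\psi(\gamma\gamma'^{-1})\,a(\gamma)\overline{a(\gamma')}\,d\gamma\,d\gamma'=\frac1{|F|}\Big\|\int a(\gamma)\,1_{F.\gamma}\,d\gamma\Big\|_2^2\ge0$$
for $a$ supported in $C$. So $\psi$ is positive definite on $C$.

By (3.1), we have $|F|\int\psi\,d\mu^{*j}=\langle P^j1_F,1_F\rangle$ for $1\le j\le k$. Put $f=P^k1_F$, so that $0\le f\le1$. Lemma 3.2 gives
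$$\int_F(1-f)\ \le\ \frac{b(F)}\kappa+\frac{|F|}{120}\ \le\ \frac{|F|}{60}.$$
Also $\int f=\int_FP^k1=|F|$, again by (3.1). It follows that
$$\|f-1_F\|_1=2\int_F(1-f)\le\frac{|F|}{30}.$$

For $\frac13<t<\frac23$, let $S_t=\{f>t\}$. On $S_t\,\triangle\,F$ we have $|f-1_F|\ge\frac13$. So $|S_t\,\triangle\,F|\le|F|/10$ for every such $t$.

It remains to find a level with small boundary. Since $(1-x)x^{2k}\le\frac1{2k}$ on $[0,1]$, the spectral theorem gives
$$\langle(1-P)f,f\rangle\le\frac{|F|}{2k}.$$
Let $D$ be the set of pairs $(x,y)$ with $f(x)>\frac13$ and $f(x)>f(y)$. Then $\omega(D)\le|\{f>\frac13\}|\le3|F|$. By (3.2) and the Cauchy–Schwarz inequality,
$$\int_{1/3}^{2/3}b(S_t)\,dt\ \le\ \iint_D(f(x)-f(y))\,d\omega\ \le\ (3|F|)^{1/2}\Big(\frac{|F|}{2k}\Big)^{1/2}.$$
So some level $t$ satisfies $b(S_t)\le4|F|/\sqrt k\le\frac\delta{20}|F|$.

(c) Fix $p\in M_0$ and $\gamma\in\operatorname{supp}\mu$, and write $g=\pi(\gamma)$. Consider the set of $t\in[0,N]$ with $(p,t).\gamma\notin X$. Its length is $N$ if $p.g\notin M_0$, and $\min(N,|\beta(p,\gamma)|)$ otherwise. By (3.1) and dominated convergence,
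$$\lim_{N\to\infty}\frac{b(X)}N=\int\big|\{p\in M_0: p.\pi(\gamma)\notin M_0\}\big|\,d\mu(\gamma).$$
The map $p\mapsto p.g$ is injective and preserves measure, so the integrand is at most $|M\setminus M_0|$. Since $|X|=N|M_0|$, we obtain
$$\lim_{N\to\infty}\frac{b(X)}{|X|}\le\frac{\varepsilon}{1-\varepsilon}<2\varepsilon=\frac\delta{10}.$$
This proves (c). ∎

## 4. Periods and soficity

In this section, we deduce the three main theorems.

### 4.1 Abstract and continuous splittings

*Proof of Theorem 1.* Let $\hat G$ be a central extension of $G$ by $\mathbb R$ that splits abstractly but not continuously. We claim that $\hat G$ has property (T).

The abelian group $\hat G/\overline{[\hat G,\hat G]}$ is compactly generated. If it were not compact, there would be a non-zero continuous homomorphism $\chi:\hat G\to\mathbb R$. By (T1), $\chi$ would not factor through $G$, so it would map $\iota(\mathbb R)$ isomorphically onto $\mathbb R$. Then $\hat G=\ker\chi\times\iota(\mathbb R)$, which is a continuous splitting. So the abelianization is compact, and (T2) proves the claim.

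Take $V$ and $\varepsilon$ from Proposition 3.1. Since $G$ is sofic, it has a $(U,\varepsilon)$-approximation with $V^3\subset U$. By Proposition 2.3, its local groupoid has a flat lift. This contradicts Proposition 3.1. ∎

### 4.2 Connected groups

Let $G$ be a connected Lie group. Write $G=\tilde G/\Pi$, where $\tilde G$ is the universal cover and $\Pi\cong\pi_1(G)$. Put $\mathfrak a=\mathfrak g/[\mathfrak g,\mathfrak g]$.

The projection $\mathfrak g\to\mathfrak a$ integrates to a surjection $\chi:\tilde G\to\mathfrak a$ with kernel $[\tilde G,\tilde G]$. The period group is the finitely generated group $\Lambda=\chi(\Pi)$.

*Proof of Theorem 2.* The preimage of $[G,G]$ in $\tilde G$ is $\chi^{-1}(\Lambda)$. So $[G,G]$ is closed exactly when $\Lambda$ is closed. Since $\Lambda$ is countable, this happens exactly when it is discrete.

Suppose that $\Lambda$ is not discrete. Then a $\mathbb Z$-basis of $\Lambda$ is linearly dependent over $\mathbb R$. Hence there is a homomorphism $h:\Lambda\to\mathbb R$ that is not the restriction of a linear form on $\mathfrak a$. Since $\mathbb R$ is divisible, $h$ extends to an additive map $h:\mathfrak a\to\mathbb R$. Put
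$$\hat G=(\tilde G\times\mathbb R)\big/\{(w,h\chi(w)):w\in\Pi\}.$$
This is a central extension of $G$ by $\mathbb R$. The formula $\tilde g\,\Pi\mapsto[\t ilde g,\ h\chi(\tilde g)]$ defines an abstract splitting.

A continuous splitting would have the form $\tilde g\,\Pi\mapsto[\tilde g,\varphi(\tilde g)]$, for a continuous homomorphism $\varphi:\tilde G\to\mathbb R$ that agrees with $h\chi$ on $\Pi$. Such a $\varphi$ is a linear form composed with $\chi$, contrary to the choice of $h$. By Theorem 1, $G$ cannot be both sofic and Kazhdan. ∎

**Corollary 4.1.** *Let $E$ be a connected perfect Lie group with property (T). Suppose that $\zeta\in E$ generates an infinite discrete central subgroup. If $\theta$ is irrational, then $(E\times\mathbb T)/\langle(\zeta,\theta)\rangle$ is a connected unimodular Lie group that is not sofic.*

*Proof.* The group has (T) and is unimodular, by (T1). The preimage of its commutator subgroup in $E\times\mathbb T$ is $E\times\langle\theta\rangle$, which is not closed. Apply Theorem 2. ∎

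Taking $E=\widetilde{\mathrm{Sp}}_4(\mathbb R)$ gives the 11-dimensional example of the introduction.

### 4.3 Two families of examples

For a commutative ring $K$, let $E(K)$ be the group of $5\times5$ matrices
$$\begin{pmatrix}1&x&c\\0&A&y\\0&0&1\end{pmatrix},$$
where $A\in\mathrm{SL}_3(K)$, $x$ is a row vector, $y$ is a column vector and $c\in K$. Let $\zeta$ be the central element with $A=1$, $x=y=0$ and $c=1$.

The group $E(\mathbb R)$ is the semidirect product of $\mathrm{SL}_3(\mathbb R)$ with a Heisenberg group. It is connected and perfect, and has dimension 15.

It also has property (T). A unitary representation with almost invariant vectors has a non-zero vector fixed by $\mathrm{SL}_3(\mathbb R)$. By Mautner's lemma, this vector is fixed by every element that is contracted to $1$ under conjugation by the powers of a diagonal matrix. Such elements include the coordinate axes in $x$ and in $y$, and these generate the Heisenberg group.

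The subgroup $E(\mathbb Z)$ is a lattice in $E(\mathbb R)$, so it has (T) as well.

The connected family is
$$G_\theta=(E(\mathbb R)\times\mathbb T)\big/\langle(\zeta,\theta)\rangle .$$
The linear family consists of the closed subgroups
$$H_\theta=\left\{\begin{pmatrix}1&x&\theta x'&c\\0&A&0&y\\0&0&A'&y'\\0&0&0&1\end{pmatrix}\ :\ \begin{array}{l}A,A'\in\mathrm{SL}_3(\mathbb Z),\\ x,x',y,y'\in\mathbb Z^3,\\ c\in\mathbb R\end{array}\right\}\subset\mathrm{SL}_8(\mathbb R).$$

*Proof of Theorem 3.* Each $G_\theta$ is covered by $E(\mathbb R)\times\mathbb T$. So the $G_\theta$ are connected, 16-dimensional and locally isomorphic, and they are unimodular by (T1).

Let $\hat H\subset E(\mathbb R)\times E(\mathbb R)$ be the subgroup in which all entries are integers, except possibly the two corner entries $c_1,c_2$. It contains $E(\mathbb Z)\times E(\mathbb Z)$ as a cocompact lattice, so it has (T).

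Define $\pi:\hat H\to H_\theta$ by keeping $A,A',x,x',y,y'$ and setting $c=c_1+\theta c_2$. Multiplying matrices shows that $\pi$ is a homomorphism. It is surjective, and its kernel is central and isomorphic to $\mathbb R$. In particular, $H_\theta$ has (T) and is unimodular.

*Case 1: $\theta$ is irrational.* The group $G_\theta$ is not sofic, by Corollary 4.1.

For $H_\theta$, choose a $\mathbb Q$-linear map $\phi:\mathbb R\to\mathbb R$ with $\phi(1)=0$ and $\phi(\theta)=1$. Define a section $\sigma$ of $\pi$ by
$$(c_1,c_2)=(c-\theta\phi(c),\ \phi(c)).$$
When two elements of $\hat H$ are multiplied, the corner entries add, with a correction $(n_1,n_2)\in\mathbb Z^2$ that depends only on the other entries. The corresponding correction in $H_\theta$ is $n_1+\theta n_2$. The displayed formula is additive in $c$ and sends $n_1+\theta n_2$ to $(n_1,n_2)$. So $\sigma$ is a homomorphism.

There is no continuous splitting, because $\hat H$ has no continuous homomorphism onto $\mathbb R$. By Theorem 1, $H_\theta$ is not sofic.

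*Case 2: $\theta=a/q$ in lowest terms, with $q\ge1$.* By Example 1.3, it suffices to find residually finite lattices.

In $H_\theta$, the elements with $c\in\frac1q\mathbb Z$ form a cocompact lattice. It is the image of $E(\mathbb Z)\times E(\mathbb Z)$, so it is finitely generated. It is also linear, and hence residually finite by Mal'cev's theorem.

In $E(\mathbb R)\times\mathbb T$, the lattice $E(\mathbb Z)\times\langle\theta\rangle$ contains $(\zeta,\theta)$. Its image in $G_\theta$ is a lattice isomorphic to $E(\mathbb Z)/\langle\zeta^q\rangle$. The homomorphisms to the finite groups $E(\mathbb Z/qn\mathbb Z)/\langle\zeta^q\rangle$, for $n\ge1$, separate its points. ∎

### 4.4 Consequences and limits

**Corollary 4.2.** *Soficity of locally compact groups is not preserved by any of the following operations:*

1. *passing to a closed unimodular subgroup;*
2. *taking the quotient by a discrete central subgroup;*
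3. *forming a central extension by $\mathbb T$.*

*Proof.* Let $\theta$ be irrational. The groups $\mathrm{SL}_8(\mathbb R)$, $E(\mathbb R)\times\mathbb T$ and $E(\mathbb R)/\langle\zeta\rangle$ have the residually finite lattices $\mathrm{SL}_8(\mathbb Z)$, $E(\mathbb Z)$ and $E(\mathbb Z)/\langle\zeta\rangle$. So all three are sofic. The first contains $H_\theta$, the second covers $G_\theta$, and the third is $G_\theta/\mathbb T$. ∎

**Remark.** Property (T) cannot be dropped from Theorem 2. Replace $E(\mathbb R)$ by its Heisenberg subgroup in the definition of $G_\theta$. The period group is still non-discrete for irrational $\theta$, but the resulting group is nilpotent, and hence sofic by [BB].

**Remark.** Our connected examples are not linear, and our linear examples are not connected. We do not know whether a group that is connected, linear and unimodular must be sofic. Nor does the method decide the case of $\widetilde{\mathrm{Sp}}_4(\mathbb R)$ itself, whose period group is trivial.
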